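\documentclass[10pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}

\newcommand{\D}{\mathrm{d}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\bu}{\mathbf{u}}

\begin{document}

\title{\bf Instability of solitary and periodic water waves\\ near stagnation at the crest}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Steady two-dimensional gravity waves, symmetric and monotone between crest and trough, are shown to be linearly unstable when the speed $q_0$ of the flow at the crest is small enough. This is proved for solitary waves with constant vorticity and for periodic waves with arbitrary vorticity; interior stagnation points are allowed. The classical irrotational waves, including Stokes waves on deep water, are covered as well. The number of exponentially growing modes is at least a constant multiple of $\log(1/q_0)$. For irrotational waves this bound is obtained with the constant predicted by the theory of the almost-highest wave, and the largest real growth rate is shown to be of order $g/q_0$.
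\end{abstract}

\section{Introduction}

This paper deals with gravity waves of permanent form on a two-dimensional flow of an ideal fluid, which may be rotational and has no surface tension. In the frame moving with the wave, the flow can come close to stagnation either inside the fluid or at the crest. Our aim is to prove that an approach to stagnation at the crest makes the wave unstable, whether or not there are stagnation points below it.

The existence of such waves is well understood. The branches of irrotational periodic and solitary waves were continued up to a wave of greatest height by Toland (1978) and Amick \& Toland (1981a,\,b). The crest of that wave is a stagnation point and a corner of $120^\circ$; see Amick, Fraenkel \& Toland (1982). Large periodic waves with vorticity are due to Constantin \& Strauss (2004). Waves with interior stagnation points were found by Wahl\'en (2009) in the periodic case and by Kozlov, Kuznetsov \& Lokharu (2020) in the solitary case, both for constant vorticity. Haziot \& Wheeler (2023) constructed global curves of solitary waves in the latter setting. Recent work shows that solutions may overhang (D\'avila, del Pino, Musso \& Wheeler 2024; Cadiot \& Haziot 2026), whereas for favourable vorticity the solitary branch ends at a wave with a stagnant crest (Chu, Ding, Wang \& Zhang 2026).

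Much less is known about which of these waves can persist. Tanaka (1983, 1986) found numerically that irrotational waves acquire a real unstable eigenvalue at the first maximum of the energy, and Saffman (1985) explained this by the Hamiltonian structure. Longuet-Higgins \& Cleaver (1994) and Longuet-Higgins \& Tanaka (1997) identified it as an instability of the crest, which they related to the onset of breaking. Their computations, and those of Korotkevich, Lushnikov, Semenova \& Dyachenko (2023), indicate that \emph{every} sufficiently steep wave is unstable and that the number of growing modes increases without bound.

Most rigorous results concern small amplitudes: see Pego \& Sun (2016) for linear stability of solitary waves, Bridges \& Mielke (1995) and Nguyen \& Strauss (2023) for modulational instability, and Hur \& Lin (2008) for waves on unstable currents. The closest work on steep waves is that of Lin (2009), who treated irrotational solitary waves. Assuming that there is no secondary bifurcation, he proved instability between the first maximum of the energy and that of the speed. He also obtained unstable waves approaching the highest one. His method detects the parity of a number of eigenvalues, so it yields one growing mode and gives no information when the parity is even. On the other hand, the Morse index of the \emph{steady} problem is known to be unbounded near the highest wave; see Plotnikov (1992), Buffoni, Dancer \& Toland (2000), Shargorodsky (2013) and Kozlov \& Lokharu (2023). This alone does not imply instability, because the energy in the moving frame has infinitely many positive and negative directions.

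We prove that all waves close enough to stagnation at the crest are unstable and that the number of their growing modes tends to infinity. No assumption about bifurcations is needed. As far as we know, this is new even without vorticity, where no Stokes wave had been proved to have a growing mode of its own period.

As in Lin (2009) and Hur \& Lin (2008), the linearized problem is reduced to a family of non-symmetric elliptic problems depending on the growth rate. The new observation is that this family becomes symmetric when composed with the reflection about the crest. It therefore has an integer-valued signature, and not just a parity. The total change of the signature is governed by the difference between the numbers of even and odd negative directions of the steady problem. Monotonicity of the wave rules out the odd directions, while a nearly stagnant crest creates many even ones. Counting real eigenvalues by a difference of Morse indices goes back to the work of Grillakis (1988) and Jones (1988) on Schr\"odinger equations.

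The results are stated in Subsection 1.1. The linearized problem is reformulated in Section 2. In Section 3 it is reduced to finite dimensions, which gives a general instability criterion, Theorem 3. Theorems 1 and 2 are proved in Sections 4 and 5.

\subsection{Statement of the problem and formulation of the main results}

We take the density and the acceleration due to gravity equal to one. The water lies below the surface $S=\{Y=\eta(X)\}$, and its velocity in the moving frame is $\bu=\nabla^\perp\psi=(-\psi_Y,\psi_X)$. A steady wave satisfies
\begin{subequations}\label{steady}
\begin{alignat}{2}
\Delta\psi+\gamma(\psi)&=0 &\qquad&\text{in the fluid},\\
\psi=0,\quad |\nabla\psi|^2+2Y&=R &&\text{on } S,\\
\psi&=m &&\text{on the bottom } Y=0,
\end{alignat}
\end{subequations}
where $R$ and $m$ are constants. The functions $\gamma,\eta,\psi$ are assumed to be smooth, and the derivatives of $\eta$ and $\psi$ bounded. The surface speed $q=|\bu|$ is assumed to be positive. The sign of $\psi$ is chosen so that $\psi_\nu=-q$, where $\nu$ is the outward normal. We write $q_0$ for the speed at the crest and $q_1=\sup q$ for the speed at the trough or at infinity. Three types of waves are considered.
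\begin{itemize}
\item[(P)] Waves of period $2\ell$ on finite depth, with arbitrary $\gamma$.
\item[(D)] Waves of period $2\ell$ on infinite depth, with $\gamma=0$. The bottom condition is replaced by convergence to a uniform stream, and we put $m=\infty$.
\item[(S)] Solitary waves with constant $\gamma$. Here $\ell=\infty$, $\eta\to h>0$ and $\eta',\eta''\to0$ as $|X|\to\infty$, and the limiting parallel flow is supercritical:
\begin{equation}\label{super}
h(1+\gamma q_1)<q_1^2 .
\end{equation}
\end{itemize}
Inequality \eqref{super} holds for every solitary wave of elevation with constant vorticity (Haziot \& Wheeler 2023).

Let $\Omega$ be the part of the fluid with $|X|<\ell$, its sides being identified in the periodic cases, and let $S$ now denote its upper boundary. Their parts with $0<X<\ell$ are $\Omega_+$ and $S_+$. \emph{All waves are assumed to be even in $X$ and monotone}, that is,
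\begin{equation}\label{mono}
\psi_X<0\quad\text{in }\Omega_+\cup S_+ .
\end{equation}
If $\gamma$ is constant or the flow is unidirectional, the maximum principle shows that this just means $\eta'<0$ on $(0,\ell)$. Closed streamlines and critical levels are not excluded.

Put $D=\bu\cdot\nabla$. On $S$ we have $D=\partial_\sigma$, where $\sigma$ is the travel time from the crest, $\D\sigma=\D s/q$. If $P$ is the steady pressure, vanishing on $S$, we set $w=-P_\nu/q$. The normal component of Euler's equation gives
\begin{equation}\label{w}
w\,\D\sigma=q^{-2}\,\D X-\D\vartheta,\qquad \vartheta=-\arctan\eta' .
\end{equation}
Perturb the stream function by $e^{\lambda t}\chi$ and the pressure by $e^{\lambda t}p$, and displace the surface along $\nu$ by $e^{\lambda t}\beta/q$. The linearized time-dependent problem is
\begin{subequations}\label{lin}
\begin{alignat}{2}
\lambda\nabla^\perp\chi+\nabla(\nabla\psi\cdot\nabla\chi+p)+\gamma(\psi)\nabla\chi-\Delta\chi\,\nabla\psi&=0&\qquad&\text{in }\Omega,\label{lin1}\\
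(\lambda+D)\beta=D\chi,\qquad p&=w\beta&&\text{on }S,\label{lin2}
\end{alignat}
\end{subequations}
with $\chi=0$ on the bottom. A \emph{growing mode} is a solution with real $\lambda>0$, $0\ne\nabla\chi\in H^1(\Omega)$ and $\beta\in L^2(S)$. Thus it is localized in case (S) and has the period of the wave otherwise. By $\N(\Lambda)$ we denote the number of linearly independent growing modes with $\lambda>\Lambda$, and $\N=\N(0)$.

\begin{theorem}
Let a wave of type {\rm(P)} or {\rm(S)} satisfy
\begin{equation}\label{K}
|\nabla\psi|+|\gamma(\psi)|+|\gamma'(\psi)|\le K,\qquad K^{-1}\le\eta(0)\le K .
\end{equation}
Then
\begin{equation}\label{count}
\N\ge c\log\frac{q_1}{q_0}-C,
\end{equation}
where $c,C>0$ depend only on $K$. For irrotational waves of all three types, \eqref{count} holds with absolute constants and without assumption \eqref{K}.
\end{theorem}

Hence, along any family that approaches stagnation at the crest with $K$ bounded and $q_1$ bounded below, all waves are eventually unstable and $\N\to\infty$.

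In the irrotational case we can also locate the growth rates. Let $\Xi\le\infty$ be the increment of the velocity potential between crest and trough, and choose the unit of length so that $\min\{\Xi,m\}=1$. Let $\mu=0.714\ldots$ be the positive root of
\[
\mu\tanh(\pi\mu/2)=1/\sqrt3 .
\]

\begin{theorem}
Consider irrotational waves of type {\rm(P)}, {\rm(D)} or {\rm(S)} with $|\eta'|\le\sqrt3$ and $q_0\le1$.

{\rm(i)} Every growing mode has $\lambda\le C/q_0$, where $C$ is an absolute constant.

{\rm(ii)} For every $\epsilon>0$ there is $C_\epsilon$, independent of the wave, such that
\[
\N(\Lambda)\ge\Big(\frac{3\mu}{\pi}-\epsilon\Big)\log\frac1{q_0\Lambda}-C_\epsilon
\qquad\text{for }1\le\Lambda\le1/q_0 .
\]
In particular, for small $q_0$ the largest real growth rate lies between two absolute multiples of $1/q_0$.
\end{theorem}

The slope condition holds on the classical branches, where the inclination is below $31.15^\circ$ (Amick 1987). According to the formal theory of Longuet-Higgins \& Fox (1978), extrema of the energy occur at intervals $\pi/(3\mu)$ in $\log q_0$. So (ii) gives asymptotically one growing mode for each of them, as the computations suggest. We prove no matching upper bound for $\N$, and nonlinear instability is not considered.

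\section{Reformulation of the problem}

\subsection{A family of bilinear forms}

Let $\V$ consist of the functions in $H^1(\Omega)$ vanishing on the bottom. In case (D) it consists of the functions with finite Dirichlet integral, taken modulo constants. The norm is $\|\chi\|=\|\nabla\chi\|_{L^2(\Omega)}$. The norm of $L^2(S,\D\sigma)$ is denoted by $|\cdot|_2$.

The field $\bu$ is divergence-free and tangent to the boundary, so $D$ is skew-adjoint in both $L^2(\Omega)$ and $L^2(S,\D\sigma)$. In either space we put
\[
\CC_\lambda=D(\lambda+D)^{-1},\qquad\lambda>0 .
\]
These operators have norm at most one and are norm-continuous in $\lambda$. As $\lambda\to0$, both $\CC_\lambda$ and $\CC_\lambda^*$ converge strongly to $\CC_0=I-\Pi$, where $\Pi$ is the orthogonal projector onto $\ker D$. On $S$, the operator $\Pi$ is the mean value for periodic waves and zero for solitary ones.

On $S$, the operator $\CC_\lambda$ is the Fourier multiplier $ik/(\lambda+ik)$ in the variable $\sigma$. Therefore
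\begin{equation}\label{half}
|\CC_\lambda\chi|_2^2=|\CC_\lambda^*\chi|_2^2\le\frac{[\chi]^2}{2\lambda},
\qquad\text{where }[\chi]=\big|\,|D|^{1/2}\chi\big|_2 .
\end{equation}
For $\lambda\ge0$ we define a bounded form on $\V$ by
\[
a_\lambda(\chi,\varphi)=\int_\Omega\big\{\nabla\chi\cdot\nabla\varphi-\gamma'(\psi)(\CC_\lambda\chi)\varphi\big\}
-\int_S\big\{w\,(\CC_\lambda\chi)(\CC_\lambda^*\varphi)+\gamma(0)(\CC_\lambda\chi)\varphi\big\}\,\D\sigma .
\]

\begin{lemma}\label{equiv}
A non-zero $\chi\in\V$ defines a growing mode with rate $\lambda>0$ if and only if $a_\lambda(\chi,\cdot)=0$.
\end{lemma}

\begin{proof}
The curl of \eqref{lin1} is $(\lambda+D)\Delta\chi+\gamma'(\psi)D\chi=0$. The scalar product of \eqref{lin1} with $\bu$, restricted to $S$, is
\begin{equation}\label{tang}
(\lambda+D)(q\chi_\nu)=D\big(p+\gamma(0)\chi\big).
\end{equation}
By \eqref{lin2}, $\beta=\CC_\lambda\chi$. Hence
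\begin{equation}\label{ell}
-\Delta\chi=\gamma'(\psi)\CC_\lambda\chi\ \text{ in }\Omega,\qquad
q\chi_\nu=\CC_\lambda\big(w\,\CC_\lambda\chi+\gamma(0)\chi\big)\ \text{ on }S,
\end{equation}
and $a_\lambda(\chi,\cdot)=0$ is the weak form of this problem.

Conversely, a weak solution has $\Delta\chi\in L^2$ and $\chi_\nu\in H^{1/2}$, so $\nabla\chi\in H^1$. The first equation in \eqref{ell} shows that \eqref{lin1} can be solved for $p$, up to a constant. This $p$ satisfies \eqref{tang}. With $\beta=\CC_\lambda\chi$, the second equation in \eqref{ell} then gives $D(p-w\beta)=0$. We fix the constant so that $p=w\beta$ on $S$. In particular, $p$ is periodic if the wave is.
\end{proof}

\subsection{Reflection about the crest}

Write $\chi^\#(X,Y)=\chi(-X,Y)$, and split $\V=\V_e\oplus\V_o$ into even and odd functions. Reflection reverses the flow, so $\CC_\lambda^*\varphi^\#=(\CC_\lambda\varphi)^\#$. Moreover, $w$ and $\psi$ are even, and $\CC_\lambda$ commutes with multiplication by $\gamma'(\psi)$. It follows that the form
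\[
b_\lambda(\chi,\varphi)=a_\lambda(\chi,\varphi^\#)
\]
is \emph{symmetric}. It has the same kernel as $a_\lambda$. We abbreviate $a_\lambda(\chi)=a_\lambda(\chi,\chi)$, and likewise for other forms. Then
\begin{equation}\label{sign}
b_\lambda(\chi)=a_\lambda(\chi)\ \text{ on }\V_e,\qquad b_\lambda(\chi)=-a_\lambda(\chi)\ \text{ on }\V_o .
\end{equation}
Since $\Pi$ commutes with the reflection, $\V_e$ and $\V_o$ are orthogonal with respect to $a_0$.

\subsection{Positivity up to compact terms}

\begin{lemma}\label{comp}
For each wave there is $c>0$ such that the following holds.

{\rm(i)} If $\lambda_n\to\lambda\in[0,\infty)$ and $\chi_n\rightharpoonup0$ in $\V$, then $a_{\lambda_n}(\chi_n)\ge c\|\chi_n\|^2-o(1)$.

{\rm(ii)} $a_\lambda(\chi)\ge\frac12\|\chi\|^2$ for all sufficiently large $\lambda$.
\end{lemma}

\begin{proof}
Part (ii) follows from \eqref{half}, the trace theorem, and the bound $\|\CC_\lambda\chi\|_{L^2(\Omega)}\le\lambda^{-1}\sup|\bu|\,\|\chi\|$. For periodic waves, (i) follows from the compactness of the embedding and of the trace map.

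Consider a solitary wave. Then $\gamma'=0$, and $w\to1/q_1$ at infinity. The functions $\CC_{\lambda_n}\chi_n$ are bounded in $H^{1/2}(S)$. They tend weakly to zero, because $\CC^*_{\lambda_n}$ converges strongly. So they tend to zero in $L^2_{\rm loc}$, and replacing $w$ by $1/q_1$ changes $a_{\lambda_n}(\chi_n)$ by $o(1)$.

If $x\in[0,1]$ is the real part of the symbol of $\CC_\lambda$, then the real part of its square is $2x^2-x\le x$. The integral over $S$ is therefore at most $(q_1^{-1}+\gamma)_+|\chi_n|_2^2+o(1)$. Finally, the inequality $\chi(X,\eta)^2\le\eta\int_0^\eta\chi_Y^2\,\D Y$ and local compactness give $|\chi_n|_2^2\le(h/q_1)\|\chi_n\|^2+o(1)$. Now (i) follows from \eqref{super}.
\end{proof}

\section{Reduction to a finite-dimensional problem}

\subsection{Counting the growing modes}

\begin{lemma}\label{sig}
Let $\Lambda>0$. Let $E\subset\V_e$ have dimension $k$, and let $O\subset\V_o$ be closed and of codimension $l$ in $\V_o$. If $b_\Lambda(\chi)<0$ for all non-zero $\chi\in E\oplus O$, then $\N(\Lambda)\ge k-l$.
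\end{lemma}

\begin{proof}
Choose $\Lambda'>\Lambda$ as in Lemma \ref{comp}(ii). There is a closed subspace $W=W_e\oplus W_o$ of finite codimension on which the forms $a_\lambda$, $\Lambda\le\lambda\le\Lambda'$, are uniformly coercive. Indeed, take an orthonormal basis of $\V$ consisting of even and odd functions. If the orthogonal complement of its first $n$ elements failed for every $n$, we would obtain a sequence contradicting Lemma \ref{comp}(i).

Shrinking $W$, we may assume that $W_o\subset O$ and $W_e\cap E=\{0\}$. Choose finite-dimensional spaces $F_e\supset E$ and $F_o\supset F_o'$ such that
\[
\V_e=F_e\oplus W_e,\qquad \V_o=F_o\oplus W_o,\qquad O=F_o'\oplus W_o .
\]
If $n=\dim F_o$, then $\dim F_o'=n-l$. Put $F=F_e\oplus F_o$.

By the Lax--Milgram lemma, for each $f\in F$ there is a unique $z=z_e+z_o\in W$ such that $a_\lambda(f+z,\cdot)$ vanishes on $W$. Since $W$ is invariant under reflection, $b_\lambda(f+z,\cdot)$ vanishes on $W$ too. The quadratic form $M_\lambda(f)=b_\lambda(f+z)$ on $F$ is continuous in $\lambda$, and its kernel is isomorphic to that of $a_\lambda$.

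For every $z'\in W$ we have $b_\lambda(f+z+z')=M_\lambda(f)+b_\lambda(z')$. Taking $z'=-z_e$ and $z'=-z_o$ and using \eqref{sign}, we get
\[
b_\lambda(f+z_e)\le M_\lambda(f)\le b_\lambda(f+z_o).
\]
The second inequality shows that $M_\Lambda$ is negative definite on $E\oplus F_o'$. So it has at least $n+k-l$ negative eigenvalues. The two inequalities also show that $M_{\Lambda'}$ is positive definite on $F_e$ and negative definite on $F_o$. So it has exactly $n$ negative eigenvalues, and the others are positive.

Number the eigenvalues of $M_\lambda$ in increasing order. Each of those numbered $n+1,\dots,n+k-l$ must vanish somewhere in $(\Lambda,\Lambda')$. It remains to apply Lemma \ref{equiv}.
\end{proof}

\subsection{An instability criterion}

The steady problem linearized about the wave has the quadratic form
\[
Q(\chi)=\int_\Omega\big\{|\nabla\chi|^2-\gamma'(\psi)\chi^2\big\}-\int_S\big(w+\gamma(0)\big)\chi^2\,\D\sigma .
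\]

\begin{lemma}\label{odd}
On $\V_o$ we have $a_0(\chi)=Q(\chi)\ge0$, with equality only if $\chi$ is a multiple of $\psi_X$.
\end{lemma}

\begin{proof}
An odd function has zero mean on $S$. So, to prove that $a_0=Q$, it suffices to show that $\Pi\chi=0$ in $\Omega$ in case (P).

By \eqref{mono}, $Y$ is strictly monotone along trajectories in each half of $\Omega$. By Poincar\'e's recurrence theorem, almost every trajectory therefore meets one of the lines $X=0$, $X=\ell$. Such a trajectory is mapped onto itself by the reflection, with time reversed. The two-sided time average of a continuous odd function along it is zero. Thus $\Pi\chi=0$ by the ergodic theorem and density.

The function $v=\psi_X$ satisfies $\Delta v+\gamma'(\psi)v=0$. Let $B=\frac12|\nabla\psi|^2+Y$. It is constant on $S$, and Bernoulli's law gives $B_\nu=q(w+\gamma(0))$ there. Since $-qv_\nu=B_X=B_\nu\nu_X$ and $v=-q\nu_X$, we find
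\[
qv_\nu=\big(w+\gamma(0)\big)v\quad\text{on }S .
\]
If $\chi$ is odd and smooth, and its restriction to $\Omega_+\cup S_+$ has compact support, integration by parts yields
\[
Q(\chi)=2\int_{\Omega_+}v^2|\nabla(\chi/v)|^2 .
\]
Such functions are dense in $\V_o$. By Fatou's lemma, the last relation holds with the sign $\ge$ on all of $\V_o$, and the assertion follows.
\end{proof}

Let $\mathfrak n$ be the largest dimension of a subspace of $\V_e$ on which $a_0$ is negative definite. For solitary waves $a_0=Q$, so $\mathfrak n$ is the Morse index of the steady problem.

\begin{theorem}\label{index}
Every wave of type {\rm(P)}, {\rm(D)} or {\rm(S)} has at least $\mathfrak n-1$ linearly independent growing modes.
\end{theorem}

\begin{proof}
Strong convergence of $\CC_\lambda$ and $\CC_\lambda^*$ shows that, for fixed $\chi$,
\begin{equation}\label{strong}
a_\lambda(\chi,\cdot)\to a_0(\chi,\cdot),\qquad a_\lambda(\cdot,\chi)\to a_0(\cdot,\chi)\qquad\text{in }\V^*\text{ as }\lambda\to0 .
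\end{equation}
Let $O$ be the orthogonal complement in $\V_o$ of the null space of $Q|_{\V_o}$. By Lemma \ref{odd}, its codimension is at most one.

We claim that $a_\lambda$ is uniformly coercive on $O$ for small $\lambda$. Otherwise there are $\lambda_n\to0$ and $\chi_n\in O$ with $\|\chi_n\|=1$, $\chi_n\rightharpoonup\chi$ and $\limsup a_{\lambda_n}(\chi_n)\le0$. By \eqref{strong} and Lemmas \ref{comp} and \ref{odd},
\[
a_{\lambda_n}(\chi_n)=Q(\chi)+a_{\lambda_n}(\chi_n-\chi)+o(1)\ge Q(\chi)+c\|\chi_n-\chi\|^2-o(1).
\]
Thus $\|\chi\|=1$ and $Q(\chi)=0$, which is impossible in $O$.

Now let $E\subset\V_e$ be a finite-dimensional space on which $a_0$ is negative definite. By \eqref{strong}, $b_\lambda$ is uniformly negative on $E$ for small $\lambda$. Its restriction to $E\times O$ tends to zero in norm, because $a_0$ vanishes there. Hence $b_\lambda$ is negative definite on $E\oplus O$ for small $\lambda$, and Lemma \ref{sig} applies.
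\end{proof}

\section{Proof of Theorem 1}

We have to bound $\mathfrak n$ from below. Put
\[
d=\eta(0)-Y,\qquad d_0=q_0^2/2,\qquad d_1=\eta(0)-\inf\eta .
\]
Then $q^2=2(d_0+d)$ on $S$ and $d_1/d_0=(q_1/q_0)^2-1$. Constants in this section depend only on $K$. In the irrotational case they are absolute, and all terms containing $K$ are to be omitted.

First we show that
\begin{equation}\label{grad}
|\nabla\psi|^2\le C(d_0+d)\quad\text{in }\Omega .
\end{equation}
Under \eqref{K}, $\Delta|\nabla\psi|^2\ge-2\gamma'(\psi)|\nabla\psi|^2\ge-2K^3$. So $|\nabla\psi|^2-q_0^2-C_1d+K^3d^2$ is bounded and subharmonic. For $C_1=2+K^3+K^4$ it is non-positive on $S$ and on the bottom, which proves \eqref{grad}.

In the irrotational case, $P=\frac12(R-|\nabla\psi|^2)-Y$ is superharmonic and vanishes on $S$. It satisfies $P_Y=-1$ on the bottom, or tends to $+\infty$ at great depth. Hence $P>0$, which is \eqref{grad} with $C=2$. We note for later use that $w>0$ in this case, by Hopf's lemma.

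Next, let $(X,\eta(0)-d)$ be a point of $S_+$. Integrate $\Delta\psi=-\gamma(\psi)$ over the part of $\Omega$ above its level, and use \eqref{grad} on the horizontal cut. This gives
\[
c\,d\sqrt{d_0+d}\le\int q\,\D s\le2X\big(Kd+C\sqrt{d_0+d}\,\big)\le CX\sqrt{d_0+d},
\]
where the integral is over the arc of $S$ above the cut. Therefore
\begin{equation}\label{cone}
d\le LX\quad\text{on }S_+
\end{equation}
for some constant $L\ge1$. In particular, $d_1\le L\ell$.

Let $r$ be the distance from the crest; it increases along $S_+$. Fix a small constant $\kappa<1/L$. For $A>1+L$ and $r_0$ with
\[
d_0\le r_0,\qquad 2Ar_0\le\kappa d_1,
\]
let $\chi$ be the piecewise linear function of $r$ that equals one on $[r_0,Ar_0]$ and zero outside $[r_0/2,2Ar_0]$. Its support lies above the level of the trough and inside $|X|<\ell$. On this support $q^2\le4\kappa d_1$, so we can choose $\kappa$ such that $Kq\le1/2$ there. We estimate
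\[
\widetilde Q(\chi)=\|\chi\|^2+K\int_\Omega\chi^2-\int_S\big(w+\gamma(0)\big)\chi^2\,\D\sigma .
\]

The first two terms are bounded independently of $A$ and $r_0$. So is $\int\chi^2\,\D\vartheta=-\int\vartheta\,\D(\chi^2)$, because $|\vartheta|<\pi/2$. Since $\D s\le\D X+|\D Y|$, we also have
\[
|\gamma(0)|\int_S\chi^2\,\D\sigma\le\frac12\int_S\chi^2q^{-2}\,\D X+C .
\]
By \eqref{cone}, $\chi=1$ on the part of $S_+$ where $r_0\le X\le Ar_0/(1+L)$, and $q^2\le2(1+L)X$ there. Using \eqref{w}, we obtain
\[
\widetilde Q(\chi)\le C-\frac12\int_S\chi^2q^{-2}\,\D X\le C-c\log A .
\]
Fix $A$ so large that the right-hand side is negative.

The choices $r_0=(4A)^jd_0$, $j=0,1,\dots$, give at least $c\log(q_1/q_0)-C$ such functions with essentially disjoint supports. Thus $\widetilde Q$ is negative definite on their span. If $\chi$ lies in this span and $\int_S\chi\,\D\sigma=0$, then $\CC_0\chi=\chi$ on $S$, and so $a_0(\chi)\le\widetilde Q(\chi)$. Hence $\mathfrak n\ge c\log(q_1/q_0)-C$, and Theorem \ref{index} completes the proof. \qed

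\section{Proof of Theorem 2}

We apply Lemma \ref{sig} at a large value of $\Lambda$, which requires estimates that are uniform in the wave. In this section $c$ and $C$ are absolute constants.

\subsection{The flow near the crest}

Let $\xi$ be the velocity potential vanishing under the crest. The coordinates $(\xi,\psi)$ are conformal and map $\Omega_+$ onto the rectangle $(0,\Xi)\times(0,m)$. Write $\bu=|\bu|(\cos\theta,-\sin\theta)$. The functions $\theta$ and $\log|\bu|$ are conjugate harmonic. We have $0<\theta\le\pi/3$ in the rectangle, and $\theta$ vanishes on its sides other than $S_+$. On $S$, with $\xi_0=q_0^3$, Bernoulli's equation and \eqref{w} give
\begin{equation}\label{nek}
-\theta_\psi=\frac{\sin\theta}{q^3},\qquad q^3=\xi_0+3\int_0^\xi\sin\theta,\qquad
\D\sigma=\frac{\D\xi}{q^2},\qquad w=\frac{\cos\theta}{q}-q^2\theta_\xi .
\end{equation}
We use the following theorem of Amick, Fraenkel \& Toland (1982): \emph{the only solution of
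\begin{equation}\label{aft}
\theta(\xi)=\frac1{3\pi}\int_0^\infty\log\Big|\frac{\xi+s}{\xi-s}\Big|\,
\frac{\sin\theta(s)}{\int_0^s\sin\theta}\,\D s,\qquad\xi>0,
\end{equation}
with $0<\inf\theta\le\sup\theta\le\pi/3$ is $\theta\equiv\pi/6$.}

\begin{lemma}\label{corner}
Put $\rho=\xi_0+\min\{|\xi|,1\}$.

{\rm(i)} On $S$ we have $c\rho\le q^3\le C\rho$ and $0<w\le C/q$.

{\rm(ii)} For every $\delta>0$ there is $M$, independent of the wave, such that
\[
|\sigma w-\sqrt3|+\Big|\frac{\xi\sigma_\xi}{\sigma}-\frac13\Big|+\frac{q_0}{\sigma}\le\delta
\qquad\text{for }M\xi_0\le\xi\le1/M .
\]
\end{lemma}

\begin{proof}
(i) Since $\theta$ is positive and harmonic, the argument of Lemma \ref{odd} gives
\[
\int\frac{\sin\theta}{\theta q^3}\,\chi^2\,\D\xi\le\|\chi\|^2
\]
for $\chi$ compactly supported in $\Omega_+\cup S_+$. For $\xi\le1$, take a cut-off function supported in $(\xi/4,\xi)\times[0,\xi)$. As $q$ is increasing, we obtain $q^3\ge c\xi$. Hence $q^3\ge c\rho$ everywhere.

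Thus the Neumann data in \eqref{nek} are at most $C/\rho$. Extend $\theta$ oddly across the other sides of the rectangle, and apply H\"older and Schauder estimates on half-discs of radius $\rho/4$. They bound the derivatives of $\theta$ of order $j$ near $S$ by $C_j\rho^{-j}$.

The bound $q^3\le C\rho$ is clear for $\xi\le1$, so it remains to consider the case $m=1$. At distance $r\le1$ from the origin of the $(\xi,\psi)$-plane we have $|\nabla\log|\bu||=|\nabla\theta|\le C/r$. Integration along quarter-circles gives $|\bu|\ge c\psi^{1/3}$ under the crest. So $\eta(0)=\int_0^1|\bu|^{-1}\D\psi\le C$, and $q^2\le q_0^2+2\eta(0)\le C$. The upper bound for $w$ now follows from \eqref{nek}, and $w>0$ was shown in Section 4.

(ii) Take any sequence of waves and points $\xi_n\to0$ with $\xi_n/\xi_{0,n}\to\infty$, and rescale $(\xi,\psi)$ by $\xi_n$. By the proof of (i), a subsequence of the functions $\theta$ converges smoothly, away from the origin, to a bounded harmonic function $\theta^*$ in a quadrant. It vanishes on $\xi=0$. On $\psi=0$,
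\[
-\theta^*_\psi=\frac{I'}{3I},\qquad\text{where } I(\xi)=\int_0^\xi\sin\theta^*,\quad c\xi\le I(\xi)\le\xi .
\]
Bounded solutions of this mixed problem are given by Green's formula, so $\theta^*$ satisfies \eqref{aft}. Choose $A$ with $\log(cA)\ge1$. Keeping only the part $\xi<s<A\xi$ of the integral, we get $\theta^*\ge2/(3\pi A)$. Therefore $\theta^*\equiv\pi/6$ on $\psi=0$.

At the points $\xi_n$ it follows that
\[
\theta\to\pi/6,\qquad \xi\theta_\xi\to0,\qquad q^3/\xi\to3/2,\qquad \sigma/q\to2 .
\]
The last limit uses dominated convergence and $q^{-2}\le C\xi^{-2/3}$. Together with \eqref{nek}, these relations show that the three quantities in (ii) tend to zero. Since the sequence was arbitrary, (ii) follows.
\end{proof}

Part (i) of the lemma has two consequences that we need. First, $|\sigma|\le C|\xi|^{1/3}\le Cq$ for $|\xi|\le1$, so
\begin{equation}\label{wb}
w\le C/q_0,\qquad w\le C\big(1+1/|\sigma|\big).
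\end{equation}
Second, $\sigma_\xi$ is comparable to $\rho^{-2/3}$, which (extended periodically) is a doubling weight with an absolute constant. So the map $\xi\mapsto\sigma$ is uniformly quasisymmetric. Its Beurling--Ahlfors (1956) extension to a half-plane is quasiconformal and respects periodicity, and hence changes Dirichlet integrals by a bounded factor. Extending $\chi$ by zero below the bottom, we conclude that
\begin{equation}\label{qs}
[\chi]\le C\|\chi\|\qquad\text{for }\chi\in\V .
\end{equation}
By \eqref{half}, \eqref{wb} and \eqref{qs}, $a_\lambda(\chi)\ge\big(1-C/(q_0\lambda)\big)\|\chi\|^2$. This proves part (i) of Theorem 2. In proving part (ii) we may assume that $q_0\Lambda$ is small and that $\Lambda$ is large, by adjusting $C_\epsilon$.

\subsection{Odd perturbations}

\begin{lemma}\label{oddbig}
There are absolute constants $\Lambda_0$ and $l$ with the following property. For every $\lambda\ge\Lambda_0$ there is a closed subspace $O\subset\V_o$, of codimension at most $l$, on which $a_\lambda(\chi)\ge\frac1{20}\|\chi\|^2$.
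\end{lemma}

\begin{proof}
For odd $\chi$, let $f=(\lambda^2-\partial_\sigma^2)^{-1}\chi$ on $S$, and put $y=-f''$. Then $\CC_\lambda\chi=y+\lambda f'$ and $\CC^*_\lambda\chi=y-\lambda f'$. Since $w>0$,
\begin{equation}\label{ay}
a_\lambda(\chi)\ge\|\chi\|^2-\int_Swy^2\,\D\sigma .
\end{equation}
Note that $[y]\le[\chi]$ and $|y|_2^2\le[\chi]^2/(2\lambda)$.

Put $\varrho=(|\sigma|+q_0)^{-1}$, and let $T\le\infty$ be the value of $\sigma$ at the trough. We have $\chi^2-y^2=\lambda^4f^2-2\lambda^2ff''$. As $f$ vanishes at $0$ and $T$,
\[
-\int_0^T\varrho ff''\,\D\sigma=\int_0^T\varrho^{-1}\big((\varrho f)'\big)^2\,\D\sigma\ge0 .
\]
Consequently,
\begin{equation}\label{contr}
\int_S\varrho y^2\,\D\sigma\le\int_S\varrho\chi^2\,\D\sigma .
\end{equation}
Moreover, $\chi$ vanishes on $\xi=0$. The Cauchy--Schwarz inequality on quarter-circles centred at the origin of the $(\xi,\psi)$-plane gives
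\begin{equation}\label{hardy}
\int_{|\xi|<1}\chi^2\,\frac{\D\xi}{|\xi|}\le\frac\pi2\|\chi\|^2 .
\end{equation}

The essential point is that $\sqrt3\cdot\frac13\cdot\frac\pi2<0.91$. Fix $\delta<0.1$ with $(\sqrt3+\delta)(\frac13+\delta)\frac\pi2<0.92$. By Lemma \ref{corner}(ii), there is an absolute constant $M$ such that
\[
w\le(\sqrt3+\delta)\varrho,\qquad \varrho\,\D\sigma\le(\tfrac13+\delta)\,\D\xi/|\xi|
\qquad\text{for }M\xi_0\le|\xi|\le1/M .
\]
The arc $J_0=\{|\xi|\le M\xi_0\}$ has length at most $Cq_0$ in the variable $\sigma$, and $w,\varrho\le C/q_0$ on it. On $J_1=\{|\xi|\ge1/M\}$ we have $w,\varrho\le C$. Combining these facts with \eqref{qs}, \eqref{contr} and \eqref{hardy}, we find
\begin{equation}\label{rem}
\int_Swy^2\,\D\sigma\le\Big(0.92+\frac C\lambda\Big)\|\chi\|^2
+\frac C{q_0}\int_{J_0}(y^2+\chi^2)\,\D\sigma+2\int_{J_1}\varrho\chi^2\,\D\sigma .
\end{equation}

Let $B$ be a large absolute constant. The part of $J_1$ where $|\sigma|>B$ is empty unless $m=1$. In that case Poincar\'e's inequality in $\psi$ bounds its contribution to \eqref{rem} by $CB^{-1}\|\chi\|^2$.

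For the remaining terms we use the fractional Poincar\'e inequality: if $u$ has zero mean on each of $n$ equal parts of an interval $J$, then $\int_Ju^2\,\D\sigma\le Cn^{-1}|J|\,[u]^2$. Define $O$ by imposing these conditions on $y$ and $\chi$ over $J_0$, and on $\chi$ over $S\cap\{|\sigma|\le B\}$. Its codimension is at most $3n$. By \eqref{qs}, we can choose first $B$, and then $n$ and $\Lambda_0$, so that the right-hand side of \eqref{rem} is at most $0.95\|\chi\|^2$ on $O$. The lemma follows from \eqref{ay}.
\end{proof}

\subsection{Even perturbations and completion of the proof}

Let $0<\epsilon<\mu$ and $\Lambda\ge\max\{\Lambda_0,1\}$. Define $\delta>0$ by
\[
(\mu-\epsilon)\tanh\frac{\pi(\mu-\epsilon)}2=\frac1{\sqrt3}-2\delta .
\]
By Lemma \ref{corner}(ii), there is $M=M(\epsilon)$ such that, for $M\xi_0\le|\xi|\le1/M$,
\[
w\,\D\sigma\ge\Big(\frac1{\sqrt3}-\delta\Big)\frac{\D\xi}{|\xi|},\qquad
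\frac{\D\sigma}{|\sigma|}\le\frac{\D\xi}{|\xi|} .
\]
Let $\kappa=\kappa(\epsilon)\le M^{-1/3}$ be a small number, to be fixed below. Put
\[
r_1=M\xi_0,\qquad r_2=(\kappa/\Lambda)^3,\qquad
\mathcal L=\log\frac{r_2}{r_1}=3\log\frac1{q_0\Lambda}-\log\frac M{\kappa^3}.
\]
We may assume that $\mathcal L>0$.

Let $(r,\alpha)$, $0<\alpha<\pi$, be polar coordinates in the $(\xi,\psi)$-plane. For each positive integer $j$ with $k_j=j\pi/\mathcal L\le\mu-\epsilon$, consider the even function equal to
\[
\sin\Big(k_j\log\frac r{r_1}\Big)\cosh\Big(k_j\Big(\frac\pi2-\alpha\Big)\Big)
\]
for $r_1<r<r_2$ and to zero elsewhere. These functions are harmonic in the half-annulus. They are orthogonal in $\V$ and also with respect to the norm
\[
|e|_*^2=\int_Se^2\,\frac{\D\xi}{|\xi|},
\]
and the $j$-th one satisfies $\|e\|^2=k_j\tanh(\pi k_j/2)\,|e|_*^2$. Every $e$ in their span is supported, on $S$, in $|\sigma|\le C\kappa/\Lambda$. Hence
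\begin{equation}\label{e}
\|e\|\le|e|_*,\qquad Q(e)\le-\delta|e|_*^2,\qquad |e|_2^2\le C\kappa\Lambda^{-1}|e|_*^2 .
\end{equation}

Put $u=e-\CC_\Lambda e$ on $S$. Let $E$ be the subspace of the span defined by the two conditions
\begin{equation}\label{two}
u(0)=0,\qquad\int_Swe\,\D\sigma=0 .
\end{equation}
Then $\dim E\ge(\mu-\epsilon)\mathcal L/\pi-3$. For $e\in E$ and $\varphi\in\V$, write $u^*=\varphi-\CC_\Lambda^*\varphi$. By \eqref{two},
\begin{equation}\label{diff}
a_\Lambda(e,\varphi)-Q(e,\varphi)=\int_Swu\,\CC_\Lambda^*\varphi\,\D\sigma
+\int_Swe\,\big(u^*-u^*(0)\big)\,\D\sigma ,
\end{equation}
where $Q(\cdot,\cdot)$ is the bilinear form associated with $Q$.

We have $u'=\Lambda\CC_\Lambda e$ and $|u|_2\le|e|_2$. Since $u(0)=0$, Hardy's inequality and \eqref{wb} give $|wu|_2\le C\Lambda|e|_2$. Similarly, $(u^*)'=-\Lambda\CC_\Lambda^*\varphi$, so
\[
\big|(u^*-u^*(0))/\sigma\big|_2\le2\Lambda|\CC_\Lambda^*\varphi|_2 ,
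\]
while $w|\sigma|\le C$ on the support of $e$. Both terms in \eqref{diff} are therefore bounded by $C\Lambda|e|_2|\CC_\Lambda^*\varphi|_2$. By \eqref{half}, \eqref{qs} and \eqref{e},
\[
|a_\Lambda(e,\varphi)-Q(e,\varphi)|\le C\kappa^{1/2}|e|_*\|\varphi\| .
\]

Let $O$ be given by Lemma \ref{oddbig} with $\lambda=\Lambda$. For $e\in E$ and $\varphi\in O$ we have $Q(e,\varphi)=0$ by parity, and so
\[
b_\Lambda(e+\varphi)=a_\Lambda(e)-2a_\Lambda(e,\varphi)-a_\Lambda(\varphi)
\le-\delta|e|_*^2-\tfrac1{20}\|\varphi\|^2+C\kappa^{1/2}|e|_*\big(|e|_*+\|\varphi\|\big).
\]
We now fix $\kappa$ so small, depending only on $\epsilon$, that the right-hand side is negative definite. Lemma \ref{sig} yields
\[
\N(\Lambda)\ge\frac{\mu-\epsilon}{\pi}\,\mathcal L-3-l
\ge\Big(\frac{3\mu}\pi-\epsilon\Big)\log\frac1{q_0\Lambda}-C_\epsilon .
\]
This proves (ii). Finally, fix $\epsilon=1/2$ and take $\Lambda=c/q_0$ with $c$ so small that the right-hand side is positive. For $q_0\le c$ this gives a growing mode with $\lambda>c/q_0$, which together with (i) proves the last assertion of Theorem 2. \qed

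\section*{References}

{\small
\begin{list}{}{\leftmargin=1.5em \itemindent=-1.5em \itemsep=0pt \parsep=0pt}
\item Amick, C. J. 1987 Bounds for water waves. \emph{Arch. Rational Mech. Anal.} {\bf 99}, 91--114.
\item Amick, C. J., Fraenkel, L. E. \& Toland, J. F. 1982 On the Stokes conjecture for the wave of extreme form. \emph{Acta Math.} {\bf 148}, 193--214.
\item Amick, C. J. \& Toland, J. F. 1981a On periodic water-waves and their convergence to solitary waves in the long-wave limit. \emph{Phil. Trans. R. Soc. Lond.} A {\bf 303}, 633--669.
\item Amick, C. J. \& Toland, J. F. 1981b On solitary water-waves of finite amplitude. \emph{Arch. Rational Mech. Anal.} {\bf 76}, 9--95.
\item Beurling, A. \& Ahlfors, L. 1956 The boundary correspondence under quasiconformal mappings. \emph{Acta Math.} {\bf 96}, 125--142.
\item Bridges, T. J. \& Mielke, A. 1995 A proof of the Benjamin--Feir instability. \emph{Arch. Rational Mech. Anal.} {\bf 133}, 145--198.
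\item Buffoni, B., Dancer, E. N. \& Toland, J. F. 2000 The sub-harmonic bifurcation of Stokes waves. \emph{Arch. Rational Mech. Anal.} {\bf 152}, 241--271.
\item Cadiot, M. \& Haziot, S. V. 2026 Global bifurcation and the constructive existence of overhanging periodic steady water waves. arXiv:2607.13567.
\item Chu, J., Ding, Q., Wang, Z. \& Zhang, Y. 2026 Extreme solitary water waves with favorable vorticity. arXiv:2612.34052.
\item Constantin, A. \& Strauss, W. 2004 Exact steady periodic water waves with vorticity. \emph{Comm. Pure Appl. Math.} {\bf 57}, 481--527.
\item D\'avila, J., del Pino, M., Musso, M. \& Wheeler, M. H. 2024 Overhanging solitary water waves. arXiv:2409.01182.
\item Grillakis, M. 1988 Linearized instability for nonlinear Schr\"odinger and Klein--Gordon equations. \emph{Comm. Pure Appl. Math.} {\bf 41}, 747--774.
\item Haziot, S. V. \& Wheeler, M. H. 2023 Large-amplitude steady solitary water waves with constant vorticity. \emph{Arch. Rational Mech. Anal.} {\bf 247}, 27.
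\item Hur, V. M. \& Lin, Z. 2008 Unstable surface waves in running water. \emph{Comm. Math. Phys.} {\bf 282}, 733--796.
\item Jones, C. K. R. T. 1988 Instability of standing waves for non-linear Schr\"odinger-type equations. \emph{Ergodic Theory Dynam. Systems} {\bf 8}$^*$, 119--138.
\item Korotkevich, A. O., Lushnikov, P. M., Semenova, A. \& Dyachenko, S. A. 2023 Superharmonic instability of Stokes waves. \emph{Stud. Appl. Math.} {\bf 150}, 119--134.
\item Kozlov, V., Kuznetsov, N. \& Lokharu, E. 2020 Solitary waves on rotational flows with an interior stagnation point. arXiv:1904.00401; published version in \emph{J. Fluid Mech.} {\bf 904}, A4.
\item Kozlov, V. \& Lokharu, E. 2023 On negative eigenvalues of the spectral problem for water waves of highest amplitude. \emph{J. Differential Equations} {\bf 342}, 239--281.
\item Lin, Z. 2009 On linear instability of 2D solitary water waves. \emph{Int. Math. Res. Not.} {\bf 2009}, 1247--1303.
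\item Longuet-Higgins, M. S. \& Cleaver, R. P. 1994 Crest instabilities of gravity waves. Part 1. The almost-highest wave. \emph{J. Fluid Mech.} {\bf 258}, 115--129.
\item Longuet-Higgins, M. S. \& Fox, M. J. H. 1978 Theory of the almost-highest wave. Part 2. \emph{J. Fluid Mech.} {\bf 85}, 769--786.
\item Longuet-Higgins, M. S. \& Tanaka, M. 1997 On the crest instabilities of steep surface waves. \emph{J. Fluid Mech.} {\bf 336}, 51--68.
\item Nguyen, H. Q. \& Strauss, W. A. 2023 Proof of modulational instability of Stokes waves in deep water. \emph{Comm. Pure Appl. Math.} {\bf 76}, 1035--1084.
\item Pego, R. L. \& Sun, S.-M. 2016 Asymptotic linear stability of solitary water waves. \emph{Arch. Rational Mech. Anal.} {\bf 222}, 1161--1216.
\item Plotnikov, P. I. 1992 Nonuniqueness of solutions of the problem of solitary waves and bifurcation of critical points of smooth functionals. \emph{Math. USSR-Izv.} {\bf 38}, 333--357.
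\item Saffman, P. G. 1985 The superharmonic instability of finite-amplitude water waves. \emph{J. Fluid Mech.} {\bf 159}, 169--174.
\item Shargorodsky, E. 2013 An estimate for the Morse index of a Stokes wave. \emph{Arch. Rational Mech. Anal.} {\bf 209}, 41--59.
\item Tanaka, M. 1983 The stability of steep gravity waves. \emph{J. Phys. Soc. Japan} {\bf 52}, 3047--3055.
\item Tanaka, M. 1986 The stability of solitary waves. \emph{Phys. Fluids} {\bf 29}, 650--655.
\item Toland, J. F. 1978 On the existence of a wave of greatest height and Stokes's conjecture. \emph{Proc. R. Soc. Lond.} A {\bf 363}, 469--485.
\item Wahl\'en, E. 2009 Steady water waves with a critical layer. \emph{J. Differential Equations} {\bf 246}, 2468--2483.
\end{list}}

\end{document}
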